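\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\claim}[2]{\medskip\noindent\underline{#1:} {\em #2}\medskip}

\begin{document}
\title{\bfseries\sffamily Why the roughness of a pinned three-dimensional manifold is of order $1/N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of a three-dimensional elastic manifold with $N$ components in a Gaussian random potential. For short-range disorder the functional renormalization group gives a vanishing roughness exponent at $N=\infty$, and the first correction has been obtained from it only near four dimensions. We prove that $1/(N+4)\le\zeta\le C_0/N$, with an absolute constant $C_0$. For power-law correlations we prove that the exponent of the large-$N$ solution is exact at finite $N$, for decay exponents up to a constant times $N$. No expansion is used. The proof is a recursion over length scales for the entropy of a biased disorder distribution. It is closed by two Ward identities, which come from local shifts and local rotations of the disorder.
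\end{abstract}

\section{Introduction}

Our subject is an elastic manifold of dimension $d$, with an $N$-component displacement field, pinned by a random potential at zero temperature. This is the standard model for domain walls and vortex lattices in a dirty medium. Its functional renormalization group (FRG) can be solved at $N=\infty$ \cite{LW1}. For short-range disorder the roughness exponent is then $\zeta=0$, so that power-law roughness is entirely an effect of finite $N$. The $\beta$-function is known at order $1/N$ \cite{LW2}, but Wiese's review \cite{W} reports a fixed point only to first order in $\epsilon=4-d$, and leaves other dimensions open.

Here we establish the order of the correction in $d=3$. We keep $N$ finite and remove the infrared cutoff first. Section \ref{model} contains the theorem, and section \ref{plan} the idea of the proof. The remaining sections give the details.

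\section{Model, observables and result}\label{model}

The field $u_x\in\R^N$ lives on the lattice $(\mathbb Z/L\mathbb Z)^3$, with $L$ a power of 2. Its energy is
\begin{equation}
\cH[u]=\tfrac12(u,Ku)+\sum_x V(x,u_x),\qquad K=-\nabla^2+m^2,\qquad G:=K^{-1},
\end{equation}
where $1/L\le m\le 1/8$. The disorder is built from a white noise $W$, whose law we call $P$:
\begin{equation}
V(x,u)=\sum_a\int k_a(u-v)\,W(x,a,\rmd v),\qquad
\overline{V(x,u)V(y,u')}=\delta_{xy}R(u-u').
\end{equation}
Fix a smooth, radial, compactly supported function $k\ge0$ on $\R^N$, not identically zero. We treat two cases.
\begin{itemize}
\item Short range (SR): there is a single term, $k_0=k$.
\item Long range (LR): $k_a(u)=2^{-a(N+\alpha)/2}k(2^{-a}u)$ for $a=0,1,\dots$, with $\alpha>0$. Then $R(u)\asymp(1+|u|)^{-\alpha}$.
\end{itemize}
The ground state is almost surely unique. Indeed, the minimal energy $E_0$ is concave in a linear source, hence differentiable for almost every source, and a shift of $u$ removes the source without changing $P$. As usual in the FRG, the roughness is read off from $\overline{|u_x|^2}\sim m^{-2\zeta}$.

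\claim{Theorem}{There is an absolute constant $C_0$ with the following property. Set
\[
\begin{array}{lll}
\mbox{SR, any $N\ge1$:}&\zeta_-=\dfrac1{N+4},&\zeta_+=\min\Big(\dfrac14,\dfrac{C_0}N\Big);\\[3mm]
\mbox{LR, $4+\alpha\le N/C_0$:}\quad&\zeta_-=\zeta_+=\dfrac1{4+\alpha}.\quad&
\end{array}
\]
Then the ground state satisfies
\begin{gather}
\kappa^{-1}m^{-2\zeta_-}\le\overline{|u_x|^2}\le\kappa\,m^{-2\zeta_+},\label{main}\\
\overline{|u_x-u_y|^2}\le\kappa\,|x-y|^{2\zeta_+},\qquad
L^{-3}\,\mathrm{Var}\,E_0\le\kappa\,m^{1-4\zeta_+},\label{main2}
\end{gather}
where $\kappa$ depends on $N$, $k$ and $\alpha$, but not on $m$ or $L$.}

Let us compare this with what is known. Balents and Fisher \cite{BF} found $\zeta\simeq\epsilon/(N+4)$ at one loop, with corrections exponentially small in $N$. The variational ansatz of M\'ezard and Parisi \cite{MP} leads to the same Flory value for $2<d<4$, but is not controlled at finite $N$. The loop expansion has reached two loops for general $N$ \cite{LW3} and three loops for $N=1$ \cite{WHL}. Its use at $\epsilon=1$ is an extrapolation. Ben Arous and Kivimae \cite{BK} have made the mean-field theory rigorous, but they send $N\to\infty$ before removing the infrared cutoff.

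At finite $N$, the closest work is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. They proved $1/(N+4)\le\zeta\le1/4$ in $d=3$, with Dirichlet boundary conditions. The lower exponent in the SR case is thus theirs, and we rederive it only to cover our boundary conditions. Dembin, Elboim and Peled \cite{DEP} proved the Flory exponent for fractional Brownian potentials, which corresponds to $-2<\alpha<0$. Our contribution is the upper bound. It has the same order in $N$ as the lower bound, and for LR disorder it matches the latter up to a prefactor.

\section{An effective temperature for each scale}\label{plan}

Until section \ref{flory}, $\zeta$ stands for $\zeta_+$. The letters $C$ and $c$ denote absolute constants, independent also of $C_0\ge1$, and $\|\cdot\|_p$ is an $L^p$ norm. Repeated component indices are summed.

Dividing $u$ by a large constant, and $\cH$ by its square, preserves the elastic term and shrinks both the amplitude and the range of $V$. If $r_a$ is the radius of the support of $k_a$, we may therefore assume
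\begin{equation}\label{norm}
R(0)\le1,\qquad \sum_{a:\,r_a>r}\int k_a^2\le r^{4-1/\zeta}\quad\mbox{for all } r\ge1 .
\end{equation}

We regularize with a temperature $T\le1/N$. Write $\cZ=\int\rmd u\,\rme^{-\cH/T}$ and $F=-T\ln\cZ$, and let $\langle\cdot\rangle$ be the thermal average. One has $|V(x,u)|\le\Xi\,(1+|u|)^{1/2}$, where $\Xi$ has Gaussian tails, so that $|F|$ grows at most like $\Xi^{4/3}$. Hence $\rme^{\pm sF}$ and thermal averages of polynomials in $u$ have all moments, uniformly in $T$. We take $T$ small depending on $L$ and the other parameters. Our bounds do not depend on it.

Length scales are powers of 2 between $N^{-1/3}$ and $\ell_*$, the largest power of 2 not exceeding $1/(8m)$. To a scale $\ell$ we attach an effective temperature and a biased disorder distribution,
\begin{equation}
T_\ell:=\ell^{1+2\zeta},\qquad Q_\ell\propto\rme^{-F/T_\ell}P .
\end{equation}
This is the ensemble with $n=T/T_\ell\le1$ replicas. Let $\nu_\ell$ be the law of $u$ when the disorder is drawn from $Q_\ell$, and then $u$ from the Gibbs measure. It is invariant under lattice translations and under $O(N)$. The physical ensemble is $Q_\infty=P$.

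We shall prove, by induction on $\ell$, the bound on the relative entropy
\begin{equation}\tag{H$_\ell$}
D(Q_\ell\|P)\le N\,(L/\ell)^3 .
\end{equation}
The squared gradient of $F$ with respect to $W$ is at most $L^3R(0)$. The Gaussian logarithmic Sobolev inequality \cite{Led} therefore gives $D(Q_\ell\|P)\le L^3/(2T_\ell^2)$. This proves (H$_\ell$) for $\ell\le1$, and for all $\ell$ if $\zeta=1/4$. In the remaining cases $N\zeta\ge C_0$.

Here is the idea, not yet a proof. If (H) holds at smaller scales, each component of $u$ has variance $\rho^2\sim\ell^{2\zeta}/\zeta$. The bias then affects the disorder only within a ball of radius $\sqrt N\rho$. By the uncertainty principle, each unit of entropy should carry a Fisher information of at least $N/\rho^2$ about the position of this ball. For a block of side $\ell$, elasticity limits the Fisher information to $N\ell/T_\ell$. The entropy per block is thus at most of order $1/\zeta$, and the induction closes when $1/\zeta\lesssim N$.

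The weak point is the addition of the Fisher informations. It fails if the whole bias sits near one random, off-center point of the ball. We exclude this by rotating different parts of the block relative to each other.

\section{Log-concavity}\label{logc}

The first step combines the statistical tilt symmetry \cite{SVBO} with Pr\'ekopa's theorem. (The latter was recently applied to spin-glass free energies in \cite{CHI}.) Let $\tilde V(x,\phi)=V(x,u_x+\phi)$ be the disorder seen from the manifold. For fixed $u$, this change of variables preserves $P$. We have $\cZ=\rme^{-(u,Ku)/2T+\psi}$, where
\[
\psi(u,\tilde V)=\ln\int\rmd\phi\,\exp\Big\{-\frac1T\Big[(u,K\phi)+\tfrac12(\phi,K\phi)+\sum_x\tilde V(x,\phi_x)\Big]\Big\}
\]
is jointly convex. The joint weight $\rme^{-\cH/T}\cZ^{n-1}$ of field and disorder becomes
\begin{equation}\label{palm}
\exp\Big\{-\frac{(u,Ku)}{2T_\ell}-\frac1T\sum_x\tilde V(x,0)-(1-n)\psi\Big\}\,\rmd u\,P(\rmd\tilde V).
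\end{equation}
Since $n\le1$ and Gaussian measures are log-concave, this measure is log-concave \cite{Bor}. Integrating out $\tilde V$ shows that $\nu_\ell$ is the Gaussian of covariance $T_\ell G$, multiplied by a log-concave function.

By Caffarelli's theorem \cite{Caf}, $\nu_\ell$ is the image of that Gaussian under a contraction for the norm $|u|_K=(u,Ku)^{1/2}$. Three Gaussian inequalities \cite{Led} therefore carry over.
\begin{itemize}
\item[(a)] Each component of $u$ has covariance at most $T_\ell G$.
\item[(b)] For $p\ge2$, $\|\Phi-E\Phi\|_p\le C\sqrt{pT_\ell}\,\|\mathrm{Lip}\,\Phi\|_p$, where $\mathrm{Lip}\,\Phi$ is the local Lipschitz constant of $\Phi$ for $|\cdot|_K$.
\item[(c)] Any law $\nu$ can be coupled with $\nu_\ell$ so that $E|u-u'|_K^2\le2T_\ell D(\nu\|\nu_\ell)$.
\end{itemize}
We also use two general facts about log-concave laws.
\begin{itemize}
\item[(d)] If $X\in\R^N$ is log-concave and $O(N)$-invariant, then $\|X\|_p\le(1+p/N)\|X\|_2$ for $p\ge2$. This follows from the log-concavity of $p\mapsto\int_0^\infty r^{p-1}\varphi(r)\,\rmd r/\Gamma(p)$, for log-concave $\varphi$ \cite{Bor}.
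\item[(e)] For a polynomial of degree at most 2 with values in any normed space, the $L^8$ norm is at most $C$ times the $L^1$ norm \cite{CW}.
\end{itemize}

\section{From entropy to displacements}\label{disp}

\claim{Lemma 1}{Let $\ell'\le\ell\le\infty$, and assume {\rm(H$_{\ell'}$)} or $\ell'=\ell$. There is a translation-invariant coupling $u=u'+\eta$ of $u\sim\nu_\ell$ and $u'\sim\nu_{\ell'}$ with
\begin{equation}\label{coup}
E|\eta|_K^2\le2NT_{\ell'}(L/\ell')^3 .
\end{equation}}

For $\ell'=\ell$ take $\eta=0$. Otherwise put $s=1/T_\ell$, $s'=1/T_{\ell'}$ and $g(s)=\ln E_P\,\rme^{-s(F-\overline F)}$. Since $g$ and $g'$ are nonnegative for $s\ge0$,
\[
D(\nu_\ell\|\nu_{\ell'})\le D(Q_\ell\|Q_{\ell'})=g(s')-g(s)-(s'-s)g'(s)\le g(s').
\]
Now $-F$ is a convex function of the Gaussian disorder, so $g(s)/s$ is convex by a theorem of W.-K.~Chen \cite{Chen}. (To apply it, approximate $F$ by its conditional expectation on finitely many modes of $W$.) As $g(s)/s$ vanishes at $s=0$, we obtain
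\begin{equation}\label{chen}
\tfrac12s'^2\,\mathrm{Var}_PF\le g(s')\le s'g'(s')-g(s')=D(Q_{\ell'}\|P).
\end{equation}
Apply (c), and average the coupling over translations. \hfill$\Box$

\claim{Lemma 2}{Let $1\le\lambda\le\ell\le\ell_*$, and assume {\rm(H$_{\ell'}$)} for all $\ell'<\ell$. Let $\bar u$ be the mean of $u$ over a cube of side $7\lambda$. Then in $\nu_\ell$
\[
E|u_x|^2\le\frac{CN}\zeta\ell^{2\zeta},\qquad
E|u_x-u_y|^2\le\frac{CN}\zeta|x-y|^{2\zeta},\qquad
E|\bar u|^2\le CN\ell^{2\zeta}\Big(\frac\ell\lambda\Big)^{1/2}.
\]
If {\rm(H)} holds up to and including $\ell_*$, the first two bounds hold in $\nu_\infty$, with $\ell=\ell_*$.}

Divide the Fourier modes into shells $4<\ell'^2K(q)\le16$, for $\ell'=1,2,4,\dots,\ell$. Such a shell contains at most $C(L/\ell')^3$ modes. By (a) for $u'$ and (\ref{coup}) for $\eta$, it contributes at most $CNT_{\ell'}/\ell'=CN\ell'^{2\zeta}$ to $E|u_x|^2$.

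The remaining modes have $K(q)\le4\ell^{-2}$. In $\nu_\ell$ they contribute, by (a), at most
\[
NT_\ell L^{-3}\sum_q\frac1{K(q)}\le\frac{CNT_\ell}\ell=CN\ell^{2\zeta},
\]
where $mL\ge1$ takes care of $q=0$. In $\nu_\infty$ they have $K(q)\ge c\ell_*^{-2}$, and are treated like one more shell.

Since the modes are uncorrelated, these contributions add up, which gives the first bound. For the second, the shell $\ell'$ acquires a factor $C\min(1,|x-y|^2/\ell'^2)$. For the third it acquires $C\min(1,\ell'^2/\lambda^2)$, and the sum is at most $CN\ell^{2\zeta}[1+\ln(\ell/\lambda)]$. \hfill$\Box$

\medskip
From here to the end of section \ref{close} we carry out one step of the induction. We fix $2\le\ell\le\ell_*$, assume (H$_{\ell'}$) for $\ell'<\ell$, and assume $N\zeta\ge1$. Let $B_0$ be a cube of side $\ell$.

\claim{Lemma 3}{There is a radius $r=C\sqrt{N/\zeta}\;\ell^\zeta\ge\ell^\zeta$ such that
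\begin{equation}\label{tube}
\nu_\ell\Big(\max_{x\in B_0}|u_x|>hr\Big)\le\rme^{-h}\qquad\mbox{for all } h\ge1 .
\end{equation}}

We pass from a corner of $B_0$ to any other site through the sublattices of spacing $\max(1,2^{-iN}\ell)$, $i=0,1,\dots$ Step $i$ involves at most $2^{3(i+1)N}$ increments. By Lemma 2 and $N\zeta\ge1$, each has $L^2$ norm at most $2^{-i}r_0$, where $r_0=C\sqrt{N/\zeta}\,\ell^\zeta$.

Use (d) with the exponent $p+3(i+1)N$. The largest increment of step $i$ then has $L^p$ norm at most $2(4+3i+p/N)2^{-i}r_0$. Summing over $i$ and adding the corner value gives $\|\max|u_x|\|_p\le C(1+p/N)r_0$. Markov's inequality with $p=2h$ yields (\ref{tube}). \hfill$\Box$

\section{Force and torque}\label{torque}

To a cube $B$ of side $\lambda$, $1\le\lambda\le\ell$, we attach a bump function $b$. It equals 1 within sup-distance $\lambda$ of $B$, vanishes beyond distance $2\lambda$, and satisfies $|b|\le1$, $|\nabla b|\le C/\lambda$ and $|\nabla^2b|\le C/\lambda^2$. Regard $u$ as a matrix with one row per site. The force and the torque on the bump are
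\begin{equation}
f_b=(Kb,u)\in\R^N,\qquad J_b(u)=u^{\mathsf T}\cK u,\qquad \cK:=Kb-bK .
\end{equation}
The $N\times N$ matrix $J_b$ is antisymmetric. For a matrix $J$ with singular values $\sigma_1\ge\sigma_2\ge\dots$, write $|J|_{(8)}=(\sum_i\sigma_i^8)^{1/8}$.

\claim{Lemma 4}{In $\nu_\ell$,
\begin{equation}\label{fJ}
\|f_b\|_4\le C\sqrt N\,\lambda^{1+\zeta},\qquad
\big\|\,|J_b|_{(8)}\big\|_8\le CN\lambda^{1+\zeta}\ell^\zeta(\ell/\lambda)^{1/4}.
\end{equation}}

By (e) it suffices to bound first moments. Let $B^+$ be the cube of side $7\lambda$ concentric with $B$. Norms of fields in this proof are taken over $B^+$.

For the force, use Lemma 1 with $\ell'=\lambda$, and note that $(b,Kb)\le C\lambda$. Then $E|f_b(u')|^2\le CN\lambda T_\lambda$ by (a). The same bound holds for $\eta$ by Cauchy--Schwarz, since its mean elastic energy in $B^+$ is at most $CNT_\lambda$.

For the torque, let $\phi^\circ=\phi-\bar\phi$ denote a field minus its mean over $B^+$. We have
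\[
(\cK\phi)_x=\sum_{y\sim x}(b_x-b_y)(\phi_y-\phi_x)-(\nabla^2b)_x\phi_x ,
\]
so Poincar\'e's inequality gives
\begin{equation}\label{poinc}
|\phi^\circ|\le C\lambda|\nabla\phi|,\qquad|\cK\phi^\circ|\le C\lambda^{-1}|\nabla\phi| .
\end{equation}
Set $X=|u^\circ|_\op$ and $X_0=\lambda\sqrt{NT_\lambda}$.

{\em Operator norms at a smaller scale.} First work in $\nu_{\ell'}$, with $\ell'\le\lambda$. For a unit vector $e\in\R^N$, isotropy gives
\[
E|u^\circ e|^2\le C\lambda^{3+2\zeta}/\zeta\le CX_0^2 .
\]
Here we used Lemma 2 at scale $\ell'$, or (a) if $\ell'<1$. By (\ref{poinc}), $|u^\circ e|$ has Lipschitz constant $C\lambda$, so (b) bounds its $L^N$ norm by $CX_0$. The unit sphere has a $\frac14$-net of at most $9^N$ points, and $X$ is at most twice the maximum over this net. Therefore $\|X\|_N\le CX_0$.

Next, the matrix element $e^{\mathsf T}J_b(u^\circ)e'$ has mean zero by isotropy and antisymmetry. Its local Lipschitz constant is at most $CX/\lambda$. Using (b) with $p=N$, and the net for both $e$ and $e'$, we find
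\begin{equation}\label{opb}
E_{\nu_{\ell'}}|J_b(u^\circ)|_\op\le CN\sqrt{T_\lambda T_{\ell'}} .
\end{equation}

{\em Transfer to the scale $\ell$.} In the coupling of Lemma 1, $E|\nabla\eta|^2\le CNT_{\ell'}(\lambda/\ell')^3$. The choice $\ell'=\lambda$, together with (\ref{poinc}), shows that $\|X\|_2\le CX_0$ holds in $\nu_\ell$ too. For any $\ell'\le\lambda$ we have
\[
J_b(u^\circ)-J_b(u'^\circ)=u^{\circ\mathsf T}\cK\eta^\circ-(\cK\eta^\circ)^{\mathsf T}u'^\circ .
\]
Its Hilbert--Schmidt norm is at most $[X(u)+X(u')]\,|\cK\eta^\circ|$, whence
\begin{equation}\label{hsb}
E|J_b(u^\circ)-J_b(u'^\circ)|_\HS\le CN\sqrt{T_\lambda T_{\ell'}}\,(\lambda/\ell')^{3/2}.
\end{equation}

{\em Singular values.} For any two matrices, $\sigma_p(J)\le|J'|_\op+p^{-1/2}|J-J'|_\HS$. Take $p=8^i\le N$ and $\ell'=2^{-i}\lambda$. Then (\ref{opb}) and (\ref{hsb}) give $E\sigma_{8^i}(J_b(u^\circ))\le CNT_\lambda2^{-i/2}$. Consequently
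\[
E|J_b(u^\circ)|_{(8)}\le CNT_\lambda\sum_{i\ge0}8^{(i+1)/8}\,2^{-i/2}\le CNT_\lambda .
\]

Finally, $J_b(u)-J_b(u^\circ)$ is the antisymmetrized tensor product of $\bar u$ and $u^{\circ\mathsf T}\nabla^2b$. The second vector has length at most $C\lambda^{-1/2}X$. With Lemma 2, this term is bounded in mean by the right-hand side of (\ref{fJ}), which also dominates $NT_\lambda$. \hfill$\Box$

\section{Where the bias is located}\label{where}

Write $Q=Q_\ell$, $s=1/T_\ell$ and $Z=\rmd Q/\rmd P$. For a set $S$ of indices $(x,a,v)$, let $E_S$ integrate out the white noise in $S$ under $P$. The conditional entropy of the block is
\[
D_0=E_Q\ln(Z/E_{B_0}Z).
\]
Tensorization of entropy \cite{Led} and translation invariance give $D(Q\|P)\le(L/\ell)^3D_0$. Our goal is thus $D_0\le N$.

We use F\"ollmer's representation of the entropy \cite{Fol}. Realize the white noise above $B_0$ as the endpoint of a Brownian motion $W_t$, $0\le t\le1$. Let $\cF_t$ contain its past and all the disorder outside $B_0$, and set $Z_t=E_P[Z|\cF_t]$. Denote by $\delta$ the functional derivative with respect to $W_t$. Under $Q$, the process $W_t$ is a Brownian motion with drift
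\begin{equation}\label{drift}
A_t(x,a,v)=\delta\ln Z_t=-s\,E_Q\big[\langle k_a(u_x-v)\rangle\,\big|\,\cF_t\big],\qquad x\in B_0 .
\end{equation}
With the abbreviation $\cE[\,\cdot\,]=\int_0^1\rmd t\,E_Q[\,\cdot\,]$, one has $2D_0=\cE\|A\|^2$.

Call the component $a$ {\em short} if $r_a\le r$, with $r$ as in Lemma 3. For a cube $B\subset B_0$, let $(\cdot|\cdot)_B$ be the $L^2$ product over $x\in B$, short $a$, and $v\in\R^N$. Define
\[
\cI=\cE(A|A)_{B_0},\qquad\cW_B=\cE(v^iA|v^iA)_B,\qquad\cW=\cW_{B_0}.
\]
By (\ref{norm}) and (\ref{drift}), the other components contribute at most $s^2\ell^3r^{4-1/\zeta}\le1$ to $2D_0$. Hence
\begin{equation}\label{DI}
\cI\le2D_0\le\cI+1 .
\end{equation}

\claim{Lemma 5}{If $T$ is small enough, then $\cW\le Cr^2(1+D_0)$.}

For an integer $h\ge1$, let $S=S_h$ consist of the indices with $x\in B_0$, $a$ short, and $|v|>2hr$. Put $y_S=\ln(Z/E_SZ)$ and $y=\ln(Z/E_{B_0}Z)$.

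The relative entropy of a drifted Brownian motion is at most half the mean energy of its drift \cite{Fol}. Apply this to the noise above $B_0$ and outside $S$, given the disorder outside $B_0$. It gives $2E_Q(y-y_S)\le\cE\|A\mathbf 1_{S^c}\|^2$, that is,
\begin{equation}\label{AS}
\cE\|A\mathbf 1_S\|^2\le2E_Q\,y_S .
\end{equation}

Let $\mu$ be the Gibbs probability that $\max_{B_0}|u_x|\le hr$. The restricted partition function $\mu\cZ$ does not depend on the noise in $S$. Thus $E_S\cZ^n\ge(\mu\cZ)^n$, and $y_S\le-\ln\mu$. By Lemma 3, $E_Q(1-\mu)\le\rme^{-h}$. Separating the cases $\mu\ge\frac12$ and $\mu<\frac12$, we obtain
\begin{equation}\label{yS}
E_Q\,y_S\le2\rme^{-h}+\sqrt{2\rme^{-h}}\;\|(y_S)_+\|_2 .
\end{equation}
Since $E_Q\rme^{y_S-y}=1$, the last norm is at most $C+\|y_+\|_2$.

To bound $\|y_+\|_2$ we return to the log-concave measure (\ref{palm}). Consider
\[
\hat y:=y-s(\cH[u]-F)=-s\sum_x\tilde V(x,0)-\ln E_{B_0}\rme^{n\psi}.
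\]
This is a concave function of $(u,\tilde V)$, so $\mathrm{Prob}(\hat y\ge z)$ is log-concave in $z$. By Markov's inequality, this probability is at least $\frac34$ at $z=-4E|\hat y|$ and at most $\frac14$ at $z=4E|\hat y|$. It therefore decays exponentially on the scale $E|\hat y|$, and $\|\hat y_+\|_2\le CE|\hat y|$.

At fixed $L$, Laplace's method and the moment bounds of section \ref{plan} show that $\cH[u]-F\to0$ in $L^2$ as $T\to0$. We choose $T$ so small that $\|\hat y-y\|_2\le1$ for each of the finitely many scales $\ell$. Also $E_Q|y|\le D_0+2$, because $E_Q\rme^{-y}=1$. Altogether $\|y_+\|_2\le C(1+D_0)$.

Equations (\ref{AS}) and (\ref{yS}) now give
\[
\cW\le4r^2\cI+Cr^2(1+D_0)\sum_{h\ge1}(h+1)^2\rme^{-h/2},
\]
and (\ref{DI}) completes the proof. \hfill$\Box$

\section{Two Ward identities}\label{ward}

The law $P$ is invariant under $W(x,a,v)\to W(x,a,g_xv)$, where $g_x$ is a Euclidean motion of $\R^N$, chosen freely at each site. This maps $V(x,u)$ to $V(x,g_xu)$ and preserves each $\cF_t$.

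After a change of variables in $\cZ$, the motion appears only in the elastic term, which becomes $\frac12(g^{-1}u,Kg^{-1}u)$. Derivatives with respect to $g$ therefore produce only thermal averages of polynomials. They have all moments, which justifies the integrations by parts below.

An infinitesimal motion, with vector field $\xi_x(v)$, defines a derivation $\mathsf X$ on functionals of the disorder. It satisfies $E_P[\mathsf X\Psi]=0$ and $\mathsf XF=-\langle(\xi(u),Ku)\rangle$. We need the shifts $\mathsf P_b^i$, with $\xi=b_xe_i$, and the rotations $\mathsf L_b^{ij}$, with $\xi=b_x(e_iv^j-e_jv^i)$. They generate the $Q$-martingales
\begin{equation}
M_b^i:=\mathsf P_b^i\ln Z_t=sE_Q[\langle f_b^i\rangle|\cF_t],\qquad
\Omega_b^{ij}:=\mathsf L_b^{ij}\ln Z_t=sE_Q[\langle J_b^{ij}\rangle|\cF_t].
\end{equation}
The integrands in their It\^o representations are $\delta M_b$ and $\delta\Omega_b$.

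The position of the bias in a cube $B\subset B_0$ is measured by the vector
\[
Y_B^j=(v^jA|A)_B .
\]
Let $Z_t^g$ be $Z_t$ evaluated in the moved disorder, and let $A^g=\delta\ln Z^g_t$. By the chain rule, the drift evaluated in the moved disorder is $A^g(x,a,g_xv)$. Hence $Y_B^j$ becomes $((g^{-1}v)^jA^g|A^g)_B$, and differentiation gives
\begin{equation}\label{XY}
\mathsf XY_B^j=-(\xi^jA|A)_B+2\big(v^jA\,\big|\,\delta\,\mathsf X\ln Z_t\big)_B .
\end{equation}

{\em First identity.} Let $b_0$ be the bump of $B_0$. From $E_P[\mathsf P^i_{b_0}(Z_tY^i_{B_0})]=0$ and (\ref{XY}) we get
\begin{equation}\label{ward1}
N\cI=2\,\cE(v^iA|\delta M^i_{b_0})_{B_0}+\cE[M_{b_0}\cdot Y_{B_0}].
\end{equation}
Without its last term, this would be the uncertainty principle of section \ref{plan}. The last term describes a bias which is off-center in the direction of the total force.

{\em Second identity.} Let $B$ be a dyadic subcube of $B_0$, with bump $b$, and let $\hat b$ be the bump of its parent cube. By construction $\hat bb=b$. Acting on $V(x,v)$, one checks the commutator
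\[
[\mathsf P^i_{\hat b},\mathsf L_b^{ij}]=(N-1)\,\mathsf P^j_b .
\]
Integration by parts then gives
\[
E_P\big[(\mathsf P^i_{\hat b}Z_t)(\mathsf L_b^{ij}Y^j_B)-(\mathsf L_b^{ij}Z_t)(\mathsf P^i_{\hat b}Y^j_B)\big]=(N-1)\,E_P\big[(\mathsf P^j_bZ_t)Y^j_B\big].
\]
Since $b=\hat b=1$ on $B$, equation (\ref{XY}) reads
\begin{align*}
\mathsf L_b^{ij}Y_B^j&=(N-1)Y_B^i+2(v^jA|\delta\Omega_b^{ij})_B,\\
\mathsf P^i_{\hat b}Y^j_B&=-\delta_{ij}(A|A)_B+2(v^jA|\delta M^i_{\hat b})_B .
\end{align*}
The term $\delta_{ij}$ drops out against the antisymmetric $\Omega_b$. What remains is
\begin{equation}\label{ward2}
\cE[(M_b-M_{\hat b})\cdot Y_B]=\frac2{N-1}\,\cE\Big[M^i_{\hat b}\,(v^jA|\delta\Omega_b^{ij})_B-\Omega_b^{ij}\,(v^jA|\delta M^i_{\hat b})_B\Big].
\end{equation}
This identity moves the unwanted term of (\ref{ward1}) to the next smaller scale. The error involves the torque and carries a factor $1/N$.

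\section{Closing the recursion}\label{close}

Let us bound the right-hand side of (\ref{ward2}). By the martingale property, the undifferentiated factors $M_{\hat b}$ and $\Omega_b$ may be replaced by their values at $t=1$. Introduce the quadratic variations
\[
\Sigma^{ii'}=\int_0^1\rmd t\,(\delta\Omega_b^{ij}|\delta\Omega_b^{i'j})_B,\qquad
\sigma=\int_0^1\rmd t\,(\delta M^i_{\hat b}|\delta M^i_{\hat b})_B .
\]
By Cauchy--Schwarz, the two expectations are at most
\[
\cW_B^{1/2}\big(E_Q\,|M_{\hat b}(1)|^2|\Sigma|_\op\big)^{1/2}\qquad\mbox{and}\qquad
\cW_B^{1/2}\big(E_Q\,|\Omega_b(1)|_\op^2\,\sigma\big)^{1/2}.
\]
The Burkholder--Gundy inequality gives $E_Q\sigma^2\le CE_Q|M_{\hat b}(1)|^4$. Its matrix version, due to Pisier and Xu \cite{PX}, gives $E_Q\mathrm{tr}\,\Sigma^4\le CE_Q|\Omega_b(1)|_{(8)}^8$. Both constants are independent of the dimension, and restricting the quadratic variations to $B$ only decreases them. With H\"older's and Jensen's inequalities,
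\begin{equation}\label{step}
\big|\cE[(M_b-M_{\hat b})\cdot Y_B]\big|\le\frac{Cs^2}N\,\cW_B^{1/2}\,\|f_{\hat b}\|_4\,\big\|\,|J_b|_{(8)}\big\|_8 .
\end{equation}

Let $U_\lambda$ be the sum of $\cE[M_b\cdot Y_B]$ over the $(\ell/\lambda)^3$ dyadic subcubes $B$ of side $\lambda$. The last term of (\ref{ward1}) is $U_\ell$. Both $Y_B$ and $\cW_B$ are additive in $B$, and so $\sum_B\cW_B^{1/2}\le(\ell/\lambda)^{3/2}\cW^{1/2}$. Inserting Lemma 4 and $s=\ell^{-1-2\zeta}$ into (\ref{step}) yields
\begin{equation}\label{tele}
|U_\lambda-U_{2\lambda}|\le C\sqrt{N\cW}\;\ell^{-\zeta}\Big(\frac\lambda\ell\Big)^{2+2\zeta-\frac14-\frac32}\le C\sqrt{N\cW}\;\ell^{-\zeta}\Big(\frac\lambda\ell\Big)^{1/4}.
\end{equation}
This is summable over dyadic $\lambda<\ell$.

At $\lambda=1$ the cubes are single sites, where (\ref{norm}) and (\ref{drift}) give $(A|A)_B\le s^2$. Together with $\|M_b\|_2\le Cs\sqrt N$, this implies
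\[
|U_1|\le Cs^2\ell^{3/2}\sqrt{N\cW}\le C\sqrt{N\cW}\;\ell^{-\zeta}.
\]
The first term of (\ref{ward1}) is at most $2s\|f_{b_0}\|_2\sqrt{\cW}\le C\sqrt{N\cW}\,\ell^{-\zeta}$ as well. Collecting everything, and using Lemma 5 with $r^2=CN\ell^{2\zeta}/\zeta$, we arrive at
\[
N\cI\le C\sqrt{N\cW}\;\ell^{-\zeta}\le CN\sqrt{(1+D_0)/\zeta}\;.
\]
Since $D_0$ is finite, (\ref{DI}) turns this into
\begin{equation}
D_0\le C_1/\zeta ,
\end{equation}
with an absolute constant $C_1$. Only $N\zeta\ge1$ was used to obtain it. We now choose $C_0=\max(1,C_1)$. Then $N\zeta\ge C_0$ implies $D_0\le N$, which is (H$_\ell$), and the induction is complete.

Thus (H$_\ell$) holds for all $\ell\le\ell_*$. Lemma 2 bounds the displacements in the physical ensemble, and (\ref{chen}) gives $\mathrm{Var}\,F\le2NL^3\ell_*^{4\zeta-1}$. We let $T\to0$ at fixed $L$ and undo the rescaling (\ref{norm}). Since $\ell_*\asymp1/m$, this proves all the upper bounds in (\ref{main}) and (\ref{main2}).

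\section{The Flory bound}\label{flory}

It remains to prove the lower bound. In this section constants may depend on $N$, $k$ and $\alpha$. Let $\rho^2=\overline{\langle|u_x|^2\rangle}$ and $\chi_a(v)=\overline{\langle k_a(u_x-v)\rangle}$.

The mean gradient of $F$ with respect to $W(x,a,v)$ is $\chi_a(v)$. The projection of $F$ on functionals linear in $W$ is therefore $\sum_{x,a}\int\chi_a(v)\,W(x,a,\rmd v)$. Shifts commute with this projection. For the profile $b=G\delta_x$ we have $\mathsf P_b^iF=-\langle u_x^i\rangle$, and so
\[
\rho^2\ge L^{-3}\sum_qG(q)^2\,\sum_a\int|\nabla\chi_a|^2\ge\frac cm\sum_a\int|\nabla\chi_a|^2 .
\]

The function $\chi_a\ge0$ has mass $\int k_a$, at least three quarters of which lies in the ball of radius $2\rho+r_a$. Cauchy--Schwarz bounds $\int\chi_a^2$ from below, and Nash's inequality then gives
\[
\int|\nabla\chi_a|^2\ge c\,\Big(\int k_a\Big)^2(\rho+r_a)^{-N-2}.
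\]
The term $a=0$ yields $\rho^2(1+\rho)^{N+2}\ge c/m$. For LR disorder, the term with $2^a\asymp1+\rho$ yields $\rho^2(1+\rho)^{\alpha+2}\ge c/m$. Letting $T\to0$ completes the proof of the theorem. \hfill$\Box$

\section{Relation to the large-$N$ FRG and to replica symmetry breaking}

The large-$N$ solution writes the correlator as $R(u)=B(u^2)$, with $B'(x)\sim x^{-\gamma}$, and predicts $\zeta=\epsilon/[2(1+\gamma)]$ \cite{LW1,W,MP}. In our notation $\gamma=1+\alpha/2$, and at $\epsilon=1$ the prediction is $1/(4+\alpha)$. The theorem shows that it receives no correction at finite $N$, as long as $4+\alpha\le N/C_0$. This range has the optimal order in $N$: by the term $a=0$ of section \ref{flory}, the formula must fail for $\alpha>N$.

The variance in (\ref{main2}) is the renormalized disorder correlator at zero argument, and our bound has the FRG scaling form $m^{\epsilon-4\zeta}$. The replica number $T/T_\ell$ plays the role of Parisi's parameter $z$, which the variational solution \cite{MP} also links to a length scale. We have not assumed any structure for the overlaps between replicas.

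\section{Perspectives}

We have determined the order of the roughness exponent at large $N$, but not its leading coefficient. The constant $C_0$ is not evaluated, and the prediction $N\zeta\to1$ remains open. For SR disorder we also do not prove that the exponent exists; the bounds apply to its upper and lower limits.

The dimension enters at two places. In general $d$, the leading power of $\lambda/\ell$ in (\ref{tele}) would be $2(d-2)-d/2$, which is positive only for $d>8/3$. The argument therefore does not reach $d=2$ or the directed polymer. In $d=4$ the maximum of $|u_x|$ over a block is expected to outgrow the typical displacement, so that Lemma 3 would need a substitute. Both cases call for further ideas.

\end{document}
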